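\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\pf}{\noindent{\bf Proof.\ \,}}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\rp}[1]{(\ref{#1})}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{de}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\begin{center}
{\Large \bf Applications of a covering procedure to the Chevalley--Shephard--Todd theorem and norm ideals in positive characteristic}
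\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
Let a finite group $G$ act linearly on a polynomial ring $S$ over any field. We prove that the invariants form a polynomial ring if and only if $G$ is generated by reflections and the invariants are a direct summand of $S$. This version of the Chevalley--Shephard--Todd theorem was conjectured by Broer. The proof needs no classification of reflection groups. One step resembles a covering procedure of Frohardt--Griess and Griess--Lam.

We deduce the conjecture of Shank and Wehlau that a $p$-group in characteristic $p$ has polynomial invariants exactly when its norm ideal is principal. We also show that every $F$-regular ring of invariants of a finite linear group is the ring of invariants of a group of order prime to $p$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\begin{center}
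{\bf \Large Table of Notations}
\vskip 0.3cm
\small
\begin{tabular}{|c|c|c|}
\hline
{\bf Notation} & {\bf Explanation} & {\bf In the text}\\
\hline\hline
coregular & the invariants form a polynomial ring & \rp{split}\\ \hline
covering transversal & a subalgebra complementary to an ideal & \rp{reduced}, \rp{cover}\\ \hline
$[B':B]$ & degree of the extension of fraction fields & \rp{basic}\\ \hline
$G_U$, $G_v$ & pointwise stabilizer of a subspace, of a vector & \rp{basic}\\ \hline
$J(\fq)$ & elements which all of $S^\vee$ sends into $\fq$ & \rp{freerank}\\ \hline
$\nu$, norm ideal & $\nu=\sum_{g\in G}g$, and its image $\nu(S)$ & \rp{split}, \rp{sw}\\ \hline
$\fp(H,U)$ & the $H$-invariants which vanish on $U$ & \rp{reduced}\\ \hline
$R$, $R_+$ & $S^G$ and its ideal of positive degree & \rp{basic}\\ \hline
$\Red(H,U)$ & the reduced algebra $S^H/\fp(H,U)$ & \rp{reduced}\\ \hline
$\varrho(\fq)$, $\varrho$ & free rank of $S$ at $\fq$, at $R_+$ & \rp{freerank}\\ \hline
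$S$, $S^\vee$ & $k[V]$ and $\Hom_R(S,R)$ & \rp{basic}\\ \hline
split & $R$ is a direct summand of the $R$-module $S$ & \rp{split}\\ \hline
$\tau_u$ & translation by the vector $u$ & \rp{basic}\\ \hline
$W(G)$ & subgroup generated by the reflections in $G$ & \rp{split}\\ \hline
\end{tabular}
\end{center}
\newpage

\section{Introduction}

The work of Griess and Lam \cite{gl} on fixed points and norms in vertex algebras raises the question of what the same constructions say about an ordinary polynomial ring. In this article we obtain a form of the Chevalley--Shephard--Todd theorem which holds over every field.

Let $G\le GL(V)$ be finite and let $S=k[V]$. If $|G|$ is invertible in $k$, then $S^G$ is a polynomial ring exactly when $G$ is generated by reflections \cite{st,ch,serre}. If $|G|$ is not invertible, generation by reflections is still necessary \cite{serre}, but it is not sufficient. Nakajima \cite{nak} determined the $p$-groups over the prime field which have polynomial invariants, and Kemper and Malle \cite{km} determined the irreducible groups, working from the classification of irreducible reflection groups.

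Broer conjectured that the only missing condition is that $S^G$ be a direct summand of $S$ as an $S^G$-module. He proved this for irreducible groups, using \cite{km}, and for abelian groups \cite{br1,br2,br3}. For $p$-groups his conjecture is equivalent to an earlier one of Shank and Wehlau \cite{sw} about the norm ideal. Kummini and Mondal \cite{kumo} proved it for groups of order $p^3$, and for $p$-groups in dimension $4$ over the prime field. As far as we know, both conjectures have remained open in general. We prove them in \rp{main} and \rp{sw}.

\begin{de}\label{reduced}
Let $H\le GL(V)$ be a finite group which fixes a subspace $U$ pointwise. Let $\fp(H,U)$ be the ideal of $S^H$ consisting of the invariants which vanish on $U$. The reduced algebra is $\Red(H,U):=S^H/\fp(H,U)$, viewed as a subalgebra of $k[U]$. A covering transversal is a subalgebra $C$ of $S^H$ with $S^H=C\oplus\fp(H,U)$.
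\end{de}

The terms are adapted from \cite{gl}, which builds on work of Frohardt and Griess \cite{fg} for Lie algebras. In \cite{gl}, the fixed points of an automorphism of order $p$ are taken modulo norms. The quotient is covered by an algebra built from the fixed part of the underlying data, in one case through the map $x\mapsto x\otimes x\otimes x$. One then exploits the action of the centralizer on the quotient. One step of our proof is similar. Our reduced algebra is generated by $p$-power powers of coordinates on $U$ \rp{cover}, and a $p$-group which normalizes $H$ and stabilizes $U$ acts on it. That action converts the order of the $p$-group into the degree of an inseparable field extension \rp{index}.

\begin{ex}\label{first}
In characteristic $p$, let $\gamma$ act on $k[x,y]$ by $x\mapsto x$, $y\mapsto y+x$. The fixed ring is $k[x,f]$ with $f=y^p-x^{p-1}y$, and the norm ideal is generated by $x^{p-1}$. On the fixed line $x=0$ the reduced algebra is $k[y^p]$, and $k[f]$ is a covering transversal. Although $\gamma$ acts trivially on this line, its order can be read off there, as the degree of $k[y]$ over $k[y^p]$.
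\end{ex}

The application is a counting argument. Let $\varrho$ be the largest rank of a free direct summand of the $S^G$-module $S$. The hypothesis of Broer's conjecture says that $\varrho>0$, and the conclusion says that $\varrho=|G|$. We show that $|G|$ divides $\varrho$. The reflections account for the primes other than $p$ \rp{pprime}, and the reduced algebra accounts for $p$ \rp{ppart}.

We also describe all groups with the direct summand property, whether or not they are generated by reflections. This identifies the $F$-regular rings of invariants \rp{freg} and gives a proof of the criterion of Kemper and Malle without the classification \rp{kemper}. Linearity of the action cannot be dropped \rp{nonlinear}.

\section{Invariant rings over arbitrary fields}

This section fixes terminology and recalls the standard facts which we need.

\begin{nota}\label{basic}
Throughout, $k$ is a field, $V$ is a $k$-vector space of dimension $n$, and $G\le GL(V)$ is a finite group. Put $S=k[V]$, $R=S^G$ and $S^\vee=\Hom_R(S,R)$. These are graded, and $R_+$ is the ideal of $R$ spanned by the elements of positive degree.

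The pointwise stabilizer in $G$ of a subspace $U$, or of a vector $v$, is $G_U$, or $G_v$. For $u\in V$, let $\tau_u$ be the automorphism of $S$ given by $(\tau_ua)(v)=a(v+u)$. It commutes with every element of $GL(V)$ which fixes $u$.

For a finite extension of domains $B\subseteq B'$, we write $[B':B]$ for the degree of the extension of fraction fields.
\end{nota}

\begin{de}\label{split}
A reflection is a nonidentity element of $GL(V)$ which fixes a hyperplane pointwise; transvections are included. The reflections in $G$ generate a normal subgroup $W(G)$.

The group $G$ is coregular if $R$ is a polynomial ring. It is split if there is $\pi\in S^\vee$ with $\pi(1)=1$, that is, if $R$ is a direct summand of the $R$-module $S$. The norm map is $\nu=\sum_{g\in G}g\in S^\vee$, and $\nu(S)$ is the norm ideal of $R$.
\end{de}

In the literature on invariants, $\nu$ is usually called the transfer.

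\begin{prop}[see \cite{benson,bourbaki,serre}]\label{facts}
(i) The ring $R$ is a normal domain, and $S$ is a finitely generated torsion free $R$-module of rank $|G|$.

(ii) The group $G$ is coregular if and only if $S$ is a free $R$-module. In that case $S$ has a homogeneous basis containing $1$, so $G$ is split.

(iii) If $G$ is coregular, then $G=W(G)$ and every $G_U$ is coregular.

(iv) A cyclic group generated by a reflection is coregular.
\end{prop}

\begin{rem}\label{basechange}
The formation of $R$ and $S^\vee$ commutes with extension of the field $k$. So the subgroup $W(G)$, and the properties of being coregular and of being split, are unchanged by such an extension.
\end{rem}

\begin{hyp}\label{closed}
In Sections \ref{s:rank}, \ref{s:cover}, \ref{s:div} and Appendix \ref{s:app}, the field $k$ is algebraically closed of characteristic $p>0$.
\end{hyp}

\section{The free rank of a polynomial ring over its invariants}\label{s:rank}

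The following definition is modelled on the splitting ideals used in the study of the Frobenius map \cite{ae}.

\begin{de}\label{freerank}
For a prime ideal $\fq$ of $R$, put
\[
J(\fq):=\{a\in S\mid \psi(a)\in\fq\text{ for all }\psi\in S^\vee\}.
\]
It contains $\fq S$. The free rank $\varrho(\fq)$ is the rank of $S/J(\fq)$ as a module over the domain $R/\fq$. We write $\varrho:=\varrho(R_+)=\dim_k S/J(R_+)$.
\end{de}

If $\phi$ is an $R$-linear endomorphism of $S$ and $\psi\in S^\vee$, then $\psi\phi\in S^\vee$. So $J(\fq)$ is stable under every such $\phi$. In particular, it is a $G$-stable ideal of $S$. The ideal $J(R_+)$ is graded.

\begin{nota}\label{matrix}
Choose finite sets of homogeneous generators $a_i$ of $S$ and $\psi_j$ of $S^\vee$ as $R$-modules. Let $M$ be the matrix $(\psi_j(a_i))$. The map $a\mapsto(\psi_j(a)+\fq)_j$ identifies $S/J(\fq)$ with the row module of $M$ over $R/\fq$. Therefore $\varrho(\fq)$ is the rank of $M$ modulo $\fq$.
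\end{nota}

\begin{lem}\label{bounds}
If $G$ is split, then $\varrho>0$. If $\varrho\ge|G|$, then $G$ is coregular.
\end{lem}

\pf If $G$ is split, then $1\notin J(R_+)$. If $\varrho\ge |G|$, then some minor of $M$ of size $|G|$ lies outside $R_+$. The minor is homogeneous, so it is a nonzero constant. The corresponding $\psi_j$ then define a surjection $S\to R^{|G|}$. Its kernel is torsion free of rank $0$, hence is zero. Now use \rp{facts}(ii). \eop

\begin{lem}\label{extended}
Let $H\le G$ be coregular. Put $Q=S^H$ and $J'=J(\fq)\cap Q$. Then $J(\fq)=J'S$. Consequently $S/J(\fq)=S\otimes_Q Q/J'$, which as an $R$-module is a direct sum of $|H|$ copies of $Q/J'$.
\end{lem}

\pf Choose a basis of $S$ over $Q$. Each coordinate function $S\to Q\subseteq S$ is an $R$-linear endomorphism of $S$, so it maps $J(\fq)$ into $J'$. Thus $J(\fq)\subseteq J'S$. The reverse inclusion is clear. \eop

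\begin{lem}\label{generic}
Let $Z=V^G$ and $\fq=\fp(G,Z)$. Then $\varrho(\fq)=\varrho$.
\end{lem}

\pf For $z\in Z$, let $\fm_z$ be the ideal of invariants which vanish at $z$. The translation $\tau_z$ commutes with $G$. So it preserves $R$, and conjugation by $\tau_z$ permutes $S^\vee$. As $\tau_z\fm_z=R_+$, we get $\tau_zJ(\fm_z)=J(R_+)$ and $\varrho(\fm_z)=\varrho$. Hence the matrix $M$ has rank $\varrho$ at every point of $Z$. A minor of $M$ lies in $\fq$ if and only if it vanishes at every point of $Z$. So $M$ has rank $\varrho$ modulo $\fq$. \eop

\section{A covering procedure for polynomial rings}\label{s:cover}

\begin{rem}\label{normlink}
Suppose that $H$ has order $p$ and $U=V^H$. Every norm vanishes on $U$. A vector outside $U$ has a free orbit, so some norm does not vanish at it. Hence $\fp(H,U)$ is the radical of the norm ideal, and $\Red(H,U)$ is the quotient $S^H/\nu(S)$ of the type considered in \cite{gl}, taken modulo nilpotents. Fleischmann \cite{fl} studied related quotients for general groups.
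\end{rem}

The next lemma goes back to Hironaka \cite{hir}. We include a proof.

\begin{lem}\label{hironaka}
Let $B$ be a graded subalgebra of $k[U]$ which is stable under all translations of $U$. Then $B=k[y_1^{q_1},\dots,y_s^{q_s}]$ for linearly independent linear forms $y_i$ and powers $q_i\ge1$ of $p$.
\end{lem}

\pf The sets $L_e=\{\ell\in U^*\mid \ell^{p^e}\in B\}$ form an increasing chain of subspaces. Choose a basis $y_1,\dots,y_m$ of $U^*$ such that each $L_e$ is spanned by an initial segment. The subalgebra $B'$ generated by all the powers $\ell^{p^e}$ lying in $B$ then has the stated form. In particular, it is spanned by monomials in the $y_i$.

Suppose that $B\ne B'$. Take a homogeneous $f=\sum c_ay^a\in B\setminus B'$ of least degree, in multi-index notation. After subtracting an element of $B'$, we may assume that no monomial of $f$ lies in $B'$. Write
\[
f(y+w)=\sum_b f_b(y)w^b,\qquad f_b=\sum_a c_a\binom ab y^{a-b}.
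\]
Since $k$ is infinite, each $f_b$ lies in $B$. By minimality, $f_b\in B'$ for $b\ne0$.

Suppose that $c_a\binom ab\ne0$ with $b\ne0$ and $b\ne a$. Then $y^{a-b}\in B'$. Replacing $b$ by $a-b$ gives $y^b\in B'$ as well. So $y^a\in B'$, contrary to our choice. Therefore all these binomial coefficients vanish, which means that every monomial of $f$ is some $y_i^{p^e}$. As $f$ is homogeneous and $k$ is perfect, $f=\ell^{p^e}$ for a linear form $\ell$. So $f\in B'$, a contradiction. \eop

\begin{lem}\label{cover}
Let $H\le G$ fix the subspace $U$ pointwise, and let $m=\dim U$.

(i) There are a basis $y_1,\dots,y_m$ of $U^*$ and powers $q_i$ of $p$ such that
\[
\Red(H,U)=k[y_1^{q_1},\dots,y_m^{q_m}].
\]
Any preimages of these $m$ generators generate a covering transversal.

(ii) An element $g\in G$ which normalizes $H$ and stabilizes $U$ acts on $\Red(H,U)$. It acts trivially if and only if $g\in G_U$.
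\end{lem}

\pf The translations by vectors of $U$ commute with $H$. So $\Red(H,U)$ satisfies the hypothesis of \rp{hironaka}. For $\ell\in V^*$, the invariant $\prod_{h\in H}h\ell$ restricts to $\ell^{|H|}$ on $U$. Hence $s=m$, and (i) follows. If $g$ fixes each $y_i^{q_i}$, then it fixes each $y_i$. This gives (ii). \eop

The next result extends the last observation in \rp{first}.

\begin{prop}\label{index}
Let $Z=V^G$ and let $U\supset Z$ be a subspace with $\dim U=\dim Z+1$. Let $H\le G_U$, and let $P$ be a $p$-subgroup of $G$ which stabilizes $U$ and normalizes $H$. Then $|P:P\cap G_U|$ divides $[\Red(H,Z):\Red(G,Z)]$.
\end{prop}

\pf Put $B=\Red(H,U)$ and $A=P/(P\cap G_U)$. By \rp{cover}, $B$ is a graded polynomial ring on which $A$ acts faithfully. Let $C=B^A$, so that $[B:C]=|A|$.

Restriction to $Z$ maps $B$ onto $\Red(H,Z)$, a domain of Krull dimension one less than that of $B$. The kernel is a graded prime of height one. So it equals $xB$ for a homogeneous element $x$. The group $A$ stabilizes the kernel, hence the line $kx$. Since $A$ is a $p$-group, it fixes $x$.

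It follows that $xB\cap C=xC$. So $xC$ is a prime ideal, and the localization $\mathcal O$ of $C$ at $xC$ is a discrete valuation ring with uniformizer $x$. The $\mathcal O$-module $B\otimes_C\mathcal O$ is finitely generated and torsion free, hence free of rank $|A|$. Reducing modulo $x$ gives
\[
[B/xB:C/xC]=|A|.
\]
The image of $R$ in $B$ is fixed by $P$, so it lies in $C$. Therefore
\[
\Red(G,Z)\subseteq C/xC\subseteq B/xB=\Red(H,Z),
\]
and the result follows from the multiplicativity of degrees. \eop

\section{Divisors of the free rank}\label{s:div}

\subsection{The primes other than $p$}

As in Chevalley's proof \cite{ch}, we treat the reflections one at a time. The conclusion is then drawn from a character computation of Molien type.

\begin{prop}\label{pprime}
Suppose that $G=W(G)$. Then $\varrho$ is divisible by the order of every subgroup of $G$ of order prime to $p$.
\end{prop}

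\pf Let $L=S/J(R_+)$. This is a graded $S$-module of dimension $\varrho$ with a compatible action of $G$. So $G$ acts on each $\Tor_i^S(L,k)$. We claim that this action is trivial.

Let $s\in G$ be a reflection and let $Q=S^{\langle s\rangle}$. By \rp{facts}(iv) and \rp{extended}, $L=S\otimes_QL'$ for a graded quotient $L'$ of $Q$, with $s$ acting on the first factor only. Let $F_\bullet$ be a graded free resolution of $L'$ over $Q$. Since $S$ is free over $Q$, the complex $S\otimes_QF_\bullet$ is an $s$-equivariant free resolution of $L$ over $S$. So $\Tor^S_\bullet(L,k)$ is the homology of $k\otimes_QF_\bullet$, on which $s$ acts trivially. The reflections generate $G$, and the claim follows.

Let $g\in G$ have order prime to $p$. Let $\beta(g,t)\in\mathbb C[t]$ be the graded Brauer character of $L$ at $g$. Let $\lambda_1,\dots,\lambda_n$ be the complex lifts of the eigenvalues of $g$ on $V^*$. The Koszul complex $L\otimes\Lambda^\bullet V^*$ also computes $\Tor^S_\bullet(L,k)$. So the alternating sum of the graded Brauer characters of the groups $\Tor_i^S(L,k)$ is $\beta(g,t)\prod_j(1-\lambda_jt)$. By the claim, this sum does not depend on $g$. Hence
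\[
\beta(g,t)\prod_{j=1}^n(1-\lambda_jt)=\beta(1,t)\,(1-t)^n.
\]
If $g\ne1$, then some $\lambda_j\ne1$. Comparing orders of vanishing at $t=1$ gives $\beta(g,1)=0$.

Now let $D\le G$ have order prime to $p$. The Brauer character of $L$ restricts to an ordinary character of $D$ which vanishes off the identity. So $|D|$ divides $\dim L$. \eop

\subsection{The prime $p$}

\begin{prop}\label{ppart}
Suppose that for every subspace $U$ with $G_U\ne G$, the group $W(G_U)$ is coregular and has index prime to $p$ in $G_U$. Then $\varrho$ is divisible by the order of a Sylow $p$-subgroup $P$ of $G$.
\end{prop}

\pf We may assume that $G\ne1$, so that $Z:=V^G$ is a proper subspace. The $p$-group $P$ fixes a nonzero vector $v+Z$ of $V/Z$. Put $U=Z+kv$. Then $P$ stabilizes $U$, and $G_U\ne G$ because $v\notin Z$. The group $H:=W(G_U)$ is coregular and is normalized by $P$. Since $|G_U:H|$ is prime to $p$, the order of $P\cap G_U$ divides $|H|$. Put
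\[
d=[\Red(H,Z):\Red(G,Z)].
\]
By \rp{index}, $|P|$ divides $|H|\,d$. So it suffices to show that $|H|\,d$ divides $\varrho$.

Let $Q=S^H$, $\fq=\fp(G,Z)$, $\fp=\fp(H,Z)$ and $J'=J(\fq)\cap Q$. By \rp{generic} and \rp{extended},
\[
\varrho=\varrho(\fq)=|H|\cdot\operatorname{rank}_{R/\fq}(Q/J').
\]

The zero set of $\fq$ in $V$ is exactly $Z$. Indeed, if $w\notin Z$, choose $a\in S$ which vanishes on $Z$ and at no point of the orbit $Gw$. Then $\prod_{g\in G}ga$ lies in $\fq$ and does not vanish at $w$. By the Nullstellensatz, a power of $\fp$ is contained in $\fq S\cap Q\subseteq J'$.

Therefore the ideals $\fp^i+J'$ give a finite filtration of $Q/J'$ whose factors are modules over $Q/\fp=\Red(H,Z)$. The rank of such a factor over $R/\fq=\Red(G,Z)$ is $d$ times its rank over $Q/\fp$. So $d$ divides the rank of $Q/J'$, as required. \eop

\begin{rem}
When $P$ fixes $v$ itself, the factor $|H|$ already supplies $|P|$. But $P$ may fix no vector outside $V^G$. For example, let $p\ge5$ and let the symmetric group of degree $p$ act on the vectors in $k^p$ with coordinate sum $0$. Then $Z$ is spanned by $(1,\dots,1)$, we may take $v=(0,1,\dots,p-1)$, and $H=1$. Here the whole of $|P|$ comes from \rp{index}.
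\end{rem}

\section{The modular Chevalley--Shephard--Todd theorem and its consequences}

The field $k$ is now arbitrary.

\subsection{The conjecture of Broer}

\begin{conj}[\cite{br1,br2,br3}]\label{broer}
The group $G$ is coregular if and only if it is generated by reflections and is split.
\end{conj}

For an inductive proof it is better to allow all groups, because we do not know in advance that stabilizers are generated by reflections. Two reduction lemmas of Broer are recalled, with proofs, in Appendix \ref{s:app}.

\begin{thm}\label{main}
Let $k$ be any field and let $G\le GL(V)$ be finite. Then $G$ is split if and only if $W(G)$ is coregular and $|G:W(G)|$ is invertible in $k$. In particular, Conjecture \ref{broer} is true.
\end{thm}

\pf Write $W=W(G)$. Suppose that $W$ is coregular and that $|G:W|$ is invertible. By \rp{facts}(ii) there is an $S^W$-linear retraction of $S$ onto $S^W$. Composing it with the average over $G/W$ shows that $G$ is split.

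Conversely, let $G$ be split. In characteristic $0$ the conclusion is the classical theorem \cite{st,ch}. So by \rp{basechange} we may assume \rp{closed}. We use induction on $|G|$, the case $G=1$ being trivial.

Suppose that $W\ne G$. By \rp{reflsub}, $|G:W|$ is prime to $p$ and $W$ is split. As $W(W)=W$, induction shows that $W$ is coregular.

Suppose that $W=G$. Every $G_U$ is split, by \rp{stab}. So by induction the hypothesis of \rp{ppart} holds. By \rp{pprime} and \rp{ppart}, the order of every Sylow subgroup of $G$ divides $\varrho$. Hence $|G|$ divides $\varrho$. By \rp{bounds}, $\varrho>0$. So $\varrho\ge|G|$, and $G$ is coregular by \rp{bounds} again.

The last assertion follows from the first together with \rp{facts}(ii), (iii). \eop

\subsection{The norm ideal}

The conjecture of Shank and Wehlau \cite{sw} is the case of $p$-groups in the next result. The translation between principal norm ideals and splittings is due to Broer \cite{br1}.

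\begin{coro}\label{sw}
Let $k$ have characteristic $p>0$ and let $G$ be generated by elements of $p$-power order. Then $S^G$ is a polynomial ring if and only if the norm ideal $\nu(S)$ is principal.
\end{coro}

\pf The graded $S$-module $S^\vee$ is reflexive of rank one, and $S$ is factorial. So $S^\vee$ is free on a homogeneous generator $\Delta$. Thus there is a nonzero $\theta\in S$ with $\nu(a)=\Delta(\theta a)$ for all $a$.

For $g\in G$, the map $\Delta\circ g$ has the same degree as $\Delta$, so it is a scalar multiple of $\Delta$. The scalars form a character of $G$, which is trivial by the hypothesis on $G$. Hence
\[
\Delta(\theta a)=\nu(ga)=\Delta(\theta\cdot ga)=\Delta(g^{-1}\theta\cdot a)\qquad\text{for all }a\in S.
\]
So $\theta\in R$ and $\nu(S)=\theta\,\Delta(S)$.

The ideal $\Delta(S)$ consists of all values of all elements of $S^\vee$. It lies in no prime of height one, since $S$ becomes free after localizing $R$ at such a prime. So it is principal if and only if it equals $R$, that is, if and only if $G$ is split. By \rp{main}, a split $G$ has $|G:W(G)|$ prime to $p$, which here forces $G=W(G)$. So $G$ is split if and only if it is coregular. \eop

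\subsection{$F$-regular rings of invariants}

We use two theorems of Hochster and Huneke. Over a perfect field of positive characteristic, a direct summand of a polynomial ring as in \rp{split} is strongly $F$-regular, hence weakly $F$-regular \cite{hh1}. A weakly $F$-regular ring is a direct summand of each of its module-finite extension rings \cite{hh2}.

\begin{coro}\label{freg}
Let $k$ be perfect of characteristic $p>0$. The following are equivalent.

(i) The ring $S^G$ is $F$-regular (in the weak or in the strong sense).

(ii) The ring $S^{W(G)}$ is a polynomial ring and $p$ does not divide $|G:W(G)|$.

(iii) There is a finite group $\Gamma\le GL(V')$ of order prime to $p$, with $\dim V'=n$, such that $S^G\cong k[V']^\Gamma$ as $k$-algebras.
\end{coro}

\pf If (i) holds, then $G$ is split, and \rp{main} gives (ii). Assume (ii), and put $Q=S^{W(G)}$ and $\Gamma=G/W(G)$. By Maschke's theorem, $Q_+^2$ has a graded $\Gamma$-stable complement $T$ in $Q_+$. Then $Q$ is the symmetric algebra of $T$, and (iii) holds with $V'=T^*$. Finally, (iii) implies (i) because $\Gamma$ is split. \eop

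\subsection{The criterion of Kemper and Malle}

Kemper and Malle \cite{km} showed, case by case, that an irreducible reflection group is coregular if and only if the pointwise stabilizer of every nonzero subspace is coregular. For reducible groups, see \cite{step} in dimension $3$ and \cite{braun} for related results on subgroups of $SL(V)$.

\begin{coro}\label{kemper}
Let $k$ have characteristic $p>0$ and let $G$ be generated by reflections.

(i) If $G$ has a coregular subgroup of index prime to $p$, then $G$ is coregular.

(ii) Let $v$ be a vector fixed by a Sylow $p$-subgroup of $G$. Then $G$ is coregular if and only if $G_v$ is coregular.
\end{coro}

\pf Let $H$ be as in (i). Compose a retraction $S\to S^H$ with the map $|G:H|^{-1}\sum_{g\in G/H}g$. This shows that $G$ is split, so \rp{main} applies. Part (ii) follows from (i) and \rp{facts}(iii). \eop

A Sylow $p$-subgroup always fixes a nonzero vector. So the criterion of \cite{km} holds for every reflection group with $V^G=0$, and only one stabilizer has to be tested.

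\subsection{A nonlinear action}

Translations were used in \rp{generic}, \rp{cover} and \rp{stab}. The following example shows that \rp{main} is false for general graded actions on polynomial rings.

\begin{ex}\label{nonlinear}
Let $k$ have characteristic $p>0$. Let $T=k[x,s,t,z]$, with the variables in degrees $1,2,2,3$. Define graded automorphisms, fixing the variables not shown, by
\[
g_1:\ s\mapsto s+x^2,\ z\mapsto z-xt;\qquad g_2:\ t\mapsto t+x^2,\ z\mapsto z-xs.
\]
They generate an elementary abelian group $E$ of order $p^2$, which fixes the divisor $x=0$ pointwise. The ring $T^E$ is a direct summand of $T$, but it is not a polynomial ring.
\end{ex}

\pf The elements $x$, $a=s^p-x^{2p-2}s$, $b=t^p-x^{2p-2}t$ and $c=xz+st$ are invariant. So is
\[
e=(c^p-ab)/x^p=z^p+x^{p-2}(s^pt+st^p)-x^{3p-4}st.
\]
Put $D=k[x,a,b,e]$. Then $T/D_+T=k[s,t,z]/(s^p,t^p,z^p)$, so $T$ is a finitely generated free $D$-module. The ring $D[c]$ is the hypersurface $c^p=ab+x^pe$. Its singular locus is a line, so it is normal and is not a polynomial ring. Also $[T:D[c]]=p^2$. Hence $D[c]=T^E$.

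The images of $1,c,\dots,c^{p-1}$ in $T/D_+T$ are linearly independent. So $D[c]$ is a direct summand of $T$ as a $D$-module, and the restriction map
\[
\Hom_D(T,D)\to\Hom_D(D[c],D)
\]
is onto. Since $c$ satisfies a monic relation, $\Hom_D(D[c],D)\cong D[c]$ as $D[c]$-modules. By adjunction, $\Hom_{D[c]}(T,D[c])\to D[c]$, $\psi\mapsto\psi(1)$, is onto. \eop

\newpage
\appendix
\centerline{\bf \Large Appendix}

\section{The direct summand property for stabilizers and for the reflection subgroup}\label{s:app}

Both results below are due to Broer; see \cite{br1,br2}. We give proofs so that the argument for \rp{main} is complete. Hypothesis \ref{closed} is in force.

\begin{lem}\label{stab}
If $G$ is split, then $G_U$ is split for every subspace $U$.
\end{lem}

\pf Since $k$ is infinite, $H:=G_U$ is the stabilizer of a single vector $w\in U$. Put $Q=S^H$, and let
\[
\mathfrak a=\{\psi(1)\mid\psi\in\Hom_Q(S,Q)\}.
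\]
This is a graded ideal of $Q$. We must show that $\mathfrak a=Q$.

Let $\hat R$, $\hat Q$ and $\hat S_w$ be the completions of $R$, $Q$ and $S$ at $w$. Then
\[
\hat R\otimes_RS=\prod_{w'\in Gw}\hat S_{w'},\qquad \hat Q\otimes_QS=\hat S_w.
\]
Completion is flat, so taking invariants gives $\hat R=(\hat S_w)^H=\hat Q$.

A retraction $\pi:S\to R$ extends to an $\hat R$-linear map from the product to $\hat R$. The values of this map on the identity elements of the factors add up to $1$. As $\hat R$ is local, one of them is a unit. The group $G$ permutes the factors transitively by $\hat R$-algebra isomorphisms. So there is a $\hat Q$-linear map $\hat S_w\to\hat Q$ which sends $1$ to a unit.

Since $\Hom$ commutes with completion, some element of $\mathfrak a$ does not vanish at $w$. The translation $\tau_w$ commutes with $H$, so it preserves $\mathfrak a$. Hence some element of $\mathfrak a$ does not vanish at $0$. As $\mathfrak a$ is graded, $\mathfrak a=Q$. \eop

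\begin{lem}\label{reflsub}
If $G$ is split, then $W(G)$ is split and $|G:W(G)|$ is prime to $p$.
\end{lem}

\pf Put $W=W(G)$, $Q=S^W$ and $\tr=\sum_{g\in G/W}g:Q\to R$. An element of the inertia group of a height one prime of $S$ fixes a hypersurface of $V$ pointwise. So it is a reflection or the identity, and it lies in $W$. The inertia groups in $G/W$ of the height one primes of $Q$ are the images of these groups, hence are trivial. Thus $Q$ is \'etale over $R$ in codimension one, and $\tr$ generates the $Q$-module $\Hom_R(Q,R)$ at every height one prime. This module is reflexive and $Q$ is normal, so it is free on $\tr$.

By adjunction, $\pi'\mapsto\tr\circ\,\pi'$ is a degree preserving bijection from $\Hom_Q(S,Q)$ onto $S^\vee$. Take $\pi\in S^\vee$ with $\pi(1)=1$. Passing to its component of degree $0$, we may assume that $\pi$ has degree $0$. Then $\pi=\tr\circ\,\pi'$ with $\pi'(1)=c\in k$, and $1=c\,|G:W|$. So $|G:W|$ is prime to $p$, and $c^{-1}\pi'$ shows that $W$ is split. \eop

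\end{document}
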